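# Control of eigenfunctions and decay of damped waves on Anosov surfaces with Hölder curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g$ be a metric of class $C^{2,\alpha}$, $\alpha>0$, on a closed surface, with Anosov geodesic flow. For $C^\infty$ metrics, Dyatlov, Jin and Nonnenmacher proved that eigenfunctions have uniformly positive mass on every non-empty open set, and that every non-zero smooth damping gives exponential decay of waves. We prove both statements for $C^{2,\alpha}$ metrics. Under a control condition we also prove them in every dimension when the fastest unstable direction is a line, which was not known in variable curvature even for smooth metrics. The main tool is an escape function whose derivative along the flow cannot be positive as a function, but is positive as an operator because of the fractal uncertainty principle.

## 1 Introduction

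### Eigenfunctions and damped waves in negative curvature

Let $\Omega$ be a non-empty open subset of a closed negatively curved surface. If $\Omega$ is small, many geodesics never meet it, so the geometric control condition fails. Nevertheless, eigenfunctions of the Laplacian cannot concentrate on these geodesics. This was proved by Dyatlov and Jin in constant curvature [11], and by Dyatlov, Jin and Nonnenmacher in variable curvature [12]. The reason is that the uncontrolled geodesics form a set that is porous in both the stable and the unstable direction. By the fractal uncertainty principle of Bourgain and Dyatlov [4], such a set cannot carry a quantum state.

### Metrics of low regularity

The ergodic theory of Anosov geodesic flows needs only Hölder continuity of the curvature. Under geometric control, the control of waves is understood for still rougher metrics [5]. The results of [12] leave open whether the quantum statements hold in this regularity. Their proof propagates observables for times well beyond the Ehrenfest time and sums polynomially many remainders of size $O(h^\infty)$. It also uses that the weak foliations are almost $C^2$. These tools are not available for a $C^{2,\alpha}$ metric.

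We answer this question by a positive commutator argument in which no operator is propagated.

### An escape function below the Planck scale

Let $h$ be the inverse of the frequency and $X$ the geodesic vector field. The argument has three steps.

1. We integrate a function supported in the control region along the forward and backward orbits, until the expansion reaches a large constant times $h^{-1/2}$. This gives a function $G=O(\log(1/h))$. Outside the control region, $XG$ is a sum of two non-negative functions.
2. Magnified by $h^{-1/2}$ around any point, these two functions become functions of two conjugate linear coordinates. Each is at least $1$ outside a porous set. The fractal uncertainty principle, at one large but *fixed* ratio of scales, shows that the Weyl quantization of their sum is strictly positive.
3. At the scale $h^{1/2}$ the Hamiltonian is quadratic up to $O(h^{1+\alpha/2})$. Hence the quantization of $XG$ is a commutator with the Laplacian, up to a small error.

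Escape functions of logarithmic size adapted to a fractal trapped set come from Sjöstrand [21] and Sjöstrand–Zworski [22]. There they are cut off slightly above the scale $h^{1/2}$ and give upper bounds on the number of resonances. Smoothing a rough metric at the scale $h^{1/2}$ is taken from Smith [23] and Tataru [24].

## 2 Results

We first recall the one deep result that we use. A set $Y\subset\mathbb R$ is *$\nu$-porous on scales $r_0$ to $r_1$* if every interval $I$ with $r_0\le|I|\le r_1$ contains an interval of length $\nu|I|$ that is disjoint from $Y$. We write $D=-i\partial$.

**Theorem 2.1 (Fractal uncertainty principle).** ([4]; for unbounded sets, [12, Proposition 2.9].) *For every $\nu\in(0,1)$ there are $C,\kappa>0$ with the following property. If $0<\hbar\le1$ and $Y^\pm\subset\mathbb R$ are Borel sets that are $\nu$-porous on scales $\hbar$ to $1$, then*
$$\|\mathbf 1_{Y^-}(\hbar D)\,\mathbf 1_{Y^+}(x)\|_{L^2(\mathbb R)\to L^2(\mathbb R)}\le C\hbar^\kappa .$$

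Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge2$, and $g$ is a Riemannian metric of class $C^{2,\alpha}$ with $0<\alpha<1$. Norms of functions are $L^2$ norms unless indicated. We denote by $\operatorname{Op}$ the semi-classical quantization (4.3).

### 2.1 Control of eigenfunctions

**Theorem 2.2 (Control estimate).** *Assume that $n=2$ and that the geodesic flow is Anosov, as it is when the curvature is negative. Let $a\in C_c^\infty(T^*M)$ be non-negative and not identically zero on $S^*M$. There are $C,h_0>0$ such that for $0<h<h_0$ and $u\in H^2(M)$,*
$$\|u\|\le C\|\operatorname{Op}(a)u\|+\frac{C\log(1/h)}{h}\,\|(-h^2\Delta_g-1)u\|. \tag{2.1}$$

A *semi-classical measure* is a limit of the functionals $a\mapsto\langle\operatorname{Op}(a)u_h,u_h\rangle$ along a sequence $h\to0$, where $-h^2\Delta_gu_h=u_h$ and $\|u_h\|=1$.

**Corollary 2.3.** *On such a surface every semi-classical measure has support $S^*M$. For every non-empty open set $\Omega\subset M$ there is $c>0$ such that all eigenfunctions of $\Delta_g$ satisfy*
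$$\|u\|_{L^2(\Omega)}\ge c\|u\|. \tag{2.2}$$
*For every $T>0$ there is $C>0$ such that*
$$\|u\|^2\le C\int_0^T\|e^{it\Delta_g}u\|^2_{L^2(\Omega)}\,dt\qquad\text{for all }u\in L^2(M). \tag{2.3}$$

The proofs are in Section 5. Earlier results all concern smooth metrics:

- Anantharaman [1] proved that semi-classical measures of Anosov manifolds have positive entropy.
- In constant curvature, (2.1) and (2.2) are due to Dyatlov and Jin [11], and (2.3) is due to Jin [16]. See [7, 14] for recent work on non-compact hyperbolic surfaces.
- For $C^\infty$ Anosov surfaces, all three estimates are proved in [12].

#### 2.1.1 Heuristic explanation

Suppose that a function $G$ satisfied $XG+Ca\ge c>0$. An eigenfunction has zero expectation on any commutator with the Laplacian, so it would have positive mass on the support of $a$. No such $G$ exists when some invariant measure gives no mass to $\{a>0\}$, since $XG$ has zero average for that measure.

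However, we need the inequality only between operators. An operator $f^+(x)+f^-(D)$ with $f^\pm\ge0$ can be strictly positive although its symbol vanishes on a product of two Cantor sets. It suffices that these sets be porous over a finite range of scales, depending only on the porosity constant. So $G$ has to be resolved only to a fixed fraction of $h^{1/2}$, and the symbolic calculus remains valid there.

### 2.2 Decay of damped waves

**Theorem 2.4 (Spectral gap and exponential decay).** *Let $(M,g)$ be as in Theorem 2.2. Let $b\ge0$ be a Hölder continuous function on $M$, not identically zero. There are $\gamma,C>0$ such that*
$$\|(-\Delta_g-\tau^2-2i\tau b)^{-1}\|\le C|\tau|^{-1/2}\qquad\text{for }|\operatorname{Re}\tau|\ge C,\quad -\gamma\le\operatorname{Im}\tau\le1. \tag{2.4}$$
*For every $\sigma\in(0,1]$ there are $C_\sigma,\gamma_\sigma>0$ such that the solutions of $(\partial_t^2-\Delta_g+2b\,\partial_t)v=0$ satisfy*
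$$\|\nabla v(t)\|+\|\partial_tv(t)\|\le C_\sigma e^{-\gamma_\sigma t}\big(\|v(0)\|_{H^{1+\sigma}}+\|\partial_tv(0)\|_{H^\sigma}\big),\qquad t\ge0. \tag{2.5}$$

The proof is in Section 6. For smooth $g$ and $b$, exponential decay was obtained by Schenck under a pressure condition [20], by Jin in constant curvature [17], and in [12] for Anosov surfaces.

### 2.3 Higher dimensions

The next statement uses two notions defined in Section 3. The flow has a *fast direction* if one line is expanded faster than all other directions. An open set is *controlling* if it is reached from every arc tangent to the fast unstable or the fast stable line.

**Theorem 2.5 (Flows with a fast direction).** *Let $n\ge2$ and assume that the geodesic flow has a fast direction.*

1. *Estimate (2.1) holds for every non-negative $a\in C_c^\infty(T^*M)$ such that $\{a>0\}\cap S^*M$ is controlling.*
2. *Estimates (2.2) and (2.3) hold if $S^*\Omega$ is controlling.*
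3. *Estimates (2.4) and (2.5) hold if $b\ge0$ is Hölder continuous and $S^*\{b>0\}$ is controlling.*
4. *The support of every semi-classical measure contains a complete curve tangent to the fast unstable line or to the fast stable line.*

**Corollary 2.6.** *Let $(M,g_0)$ be a closed complex hyperbolic manifold. Let $\Omega$ be an open set that meets every compact immersed totally geodesic complex submanifold of positive dimension. Then (2.2)–(2.5) hold for every $C^{2,\alpha}$ metric $g$ sufficiently $C^2$-close to $g_0$ and every Hölder damping $b\ge 0$ that is positive on $\Omega$.*

The idea of using the one-dimensional uncertainty principle along the fastest direction is due to Dyatlov and Jézéquel for linear maps of tori [10]. Athreya, Dyatlov and Miller applied it to the metric $g_0$ itself [3]. For real hyperbolic manifolds see [18].

*Remark 2.7.* We do not settle the question of full support on all negatively curved manifolds of dimension at least three, since these need not have a fast direction. Nor do we treat metrics that are only $C^2$, for which our distortion estimate, Lemma A.1, is not available.

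## 3 Geodesic flows with a fast direction

Let $\varphi^t$ be the geodesic flow on $S^*M$. Its generator $X$ is of class $C^{1,\alpha}$. Lengths and distances in $T^*M$ refer to a fixed smooth auxiliary metric.

**Definition 3.1.** The flow has a *fast direction* if there is a continuous invariant splitting
$$T(S^*M)=E^-\oplus E^0\oplus E^+,\qquad \dim E^\pm=1,\qquad X\in E^0,$$
and there are $C,\lambda>0$ such that, at every point and for $t\ge0$,
$$\|d\varphi^{\pm t}|_{E^0\oplus E^\mp}\|\le Ce^{-\lambda t}\,\|d\varphi^{\pm t}|_{E^\pm}\|. \tag{3.1}$$

An Anosov geodesic flow on a surface has a fast direction, with $E^0=\mathbb RX$. In general, (3.1) applied to $X$ shows that $\varphi^{\pm t}$ expands $E^\pm$ exponentially. Since the flow is $C^{1,\alpha}$, the bundles $E^\pm$ are Hölder continuous; see for instance [15].

**Definition 3.2.** A *$\pm$-arc* is a unit speed $C^1$ curve of positive length tangent to $E^\pm$. An open set $\mathcal U\subset S^*M$ is *controlling* if, for both signs, every $\pm$-arc $\Gamma$ satisfies $\varphi^{\pm t}(\Gamma)\cap\mathcal U\ne\emptyset$ for some $t\ge0$.

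The $\pm$-arcs of length one form a compact family, by the Arzelà–Ascoli theorem. So if $\mathcal U$ is controlling, there are $T,\nu_0>0$ and a Lipschitz function $a_0\ge0$ with compact support in $\mathcal U$ such that
$$\text{every $\pm$-arc of length $1$ has a sub-arc of length $\nu_0$ on which }\int_0^Ta_0\circ\varphi^{\pm t}\,dt\ge1. \tag{3.2}$$
Conversely, (3.2) implies that $\{a_0>0\}$ is controlling, because arcs are expanded.

**Lemma 3.3.** *For an Anosov geodesic flow on a surface, every non-empty open subset of $S^*M$ is controlling.*

*Proof.* The flow preserves a volume, hence is topologically transitive [13]. The local weak stable manifolds through the points of an unstable arc cover an open set. This set contains a point with dense forward orbit. The corresponding point of the arc also has a dense forward orbit. For stable arcs we reverse time. ∎

Let $\pi:T^*M\setminus0\to S^*M$ be the radial projection. For $\rho\in T^*M\setminus0$, let $\ell^\pm_\rho(\zeta)$ be the coordinate of $d\pi_\rho(\zeta)$ along a unit vector of $E^\pm$, in the splitting above. This is a linear form on the symplectic space $T_\rho(T^*M)$, defined up to sign.

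**Lemma 3.4.** *The absolute value of the Poisson bracket $\{\ell_\rho^+,\ell_\rho^-\}$ is bounded above and away from zero on compact subsets of $T^*M\setminus0$.*

*Proof.* By continuity and homogeneity it is enough to show that the bracket is non-zero for $\rho\in S^*M$. Extend $\varphi^t$ to a homogeneous symplectic flow. Let $\tilde E^0$ be the sum of $E^0$ and the radial line; it is invariant and satisfies (3.1) in place of $E^0$. A symplectic linear map and its inverse have comparable norms, so (3.1) gives
$$\|d\varphi^t|_{E^-}\|\le C\|(d\varphi^t)^{-1}\|^{-1}\le C'\|d\varphi^t\|^{-1}.$$
Thus $\|d\varphi^t|_{E^-}\|\,\|d\varphi^t|_{\tilde E^0}\|\to0$ as $t\to+\infty$. By invariance of the symplectic form, $E^-$ is symplectically orthogonal to $\tilde E^0$. The same holds for $E^+$. Hence $E^+\oplus E^-$ is a symplectic plane with symplectic complement $\tilde E^0$, and $\ell^\pm_\rho$ are linear coordinates on this plane that vanish on $\tilde E^0$. ∎

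## 4 Semi-classical analysis at the scale $h^{1/2}$

No assumption on the dynamics is made in this section.

### 4.1 Smoothing of the metric

We fix a smooth positive density $dx$ on $M$, and use only charts in which it is the Lebesgue measure. Multiplication by $(d\mathrm{vol}_g/dx)^{1/2}$ identifies $L^2(d\mathrm{vol}_g)$ with $L^2(dx)$. It turns $-\Delta_g$ into $\sum D_ig^{ij}D_j+V$ with $V$ bounded. We make this identification from now on.

We smooth $g^{ij}$ in charts with an even mollifier at the scale $h^{1/2}$, and glue with a partition of unity. The result satisfies
$$\|g_h^{ij}-g^{ij}\|_{C^k}=O(h^{(2+\alpha-k)/2})\quad(k\le2),\qquad \|g_h^{ij}\|_{C^k}=O(h^{(2+\alpha-k)/2})\quad(k\ge3). \tag{4.1}$$
Put
$$p=|\xi|_g^2-1,\qquad p_h=\sum g_h^{ij}\xi_i\xi_j-1,\qquad P=\sum hD_i\,g_h^{ij}\,hD_j-1.$$
We write $H_p$ and $H_{p_h}$ for the Hamiltonian vector fields. By (4.1) and $H^2$ elliptic regularity for Lipschitz coefficients,
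$$\|(-h^2\Delta_g-1-P)u\|\le Ch^{1+\alpha/2}\big(\|Pu\|+\|u\|\big). \tag{4.2}$$

### 4.2 Symbols and quantization

Let $0\le\eta<\alpha/8$. A *weight* is an $h$-dependent positive function $m$ on $T^*M$, equal to $1$ outside a fixed compact set, such that
$$h^\eta\le m\le h^{-\eta},\qquad m(\rho)\le C\big(1+h^{-1/2}d(\rho,\rho')\big)^Cm(\rho').$$
The class $S(m)$ consists of the $h$-dependent smooth functions $f$ that are constant outside a fixed compact set and satisfy $|\partial^kf|\le C_kh^{-k/2}m$ for all derivatives of order $k\ge0$. When $m=1$ we take $\eta=0$.

Choose a finite atlas and real cut-offs $\chi_j$ in its charts with $\sum\chi_j^2=1$. Choose further cut-offs $0\le\tilde\chi_j\le1$, equal to $1$ near $\operatorname{supp}\chi_j$. With $f^w$ the $h$-Weyl quantization in the $j$-th chart, we set
$$\operatorname{Op}(f)=\sum_j\chi_j\,(\tilde\chi_jf)^w\,\chi_j . \tag{4.3}$$
Then $\operatorname{Op}(1)=1$, and real symbols give self-adjoint operators.

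In a chart, the change of variables $\rho=h^{1/2}\zeta$ reduces everything to the Weyl calculus with $h=1$, with order functions that are temperate uniformly in $h$. We use two facts of this calculus [25, Chapter 4].

- A symbol, or an amplitude, with all derivatives bounded gives a bounded operator on $L^2$.
- Suppose that the derivatives of order $\ge k$ of two symbols are bounded by multiples of order functions $m$ and $m'$. Then the remainder after $k$ terms in the expansion of their Weyl product is bounded, with all its derivatives, by multiples of $mm'$. These bounds are bilinear in the seminorms of the $k$-th derivatives.

The second fact follows from Taylor's formula with integral remainder, applied to the exponential that defines the Weyl product.

**Proposition 4.1.** *Let $f\in S(m)$ and $f'\in S(1/m)$. In operator norm:*

1. $\operatorname{Op}(f)=O(h^{-\eta})$.
2. $\|\operatorname{Op}(f)\operatorname{Op}(f')-\operatorname{Op}(ff')\|\le C\,|f|_m\,|h^{1/2}df'|_{1/m}+O(h^{1/2-2\eta})$, *where $|\cdot|_m$ denotes a seminorm of $S(m)$.*
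3. $\frac ih[P,\operatorname{Op}(f)]=\operatorname{Op}(H_{p_h}f)+O(h^{\alpha/2-\eta})$.
4. $[b,\operatorname{Op}(f)]=O(h^{\alpha/2-\eta})$ *for $b\in C^{0,\alpha}(M)$.*

*Moreover, if $\chi\in C_c^\infty(\mathbb R)$ equals $1$ near $0$, then*
$$\|\operatorname{Op}(1-\chi(p_h))u\|\le C\|Pu\|+Ch^{1/2}\|u\|. \tag{4.4}$$

*Proof.* Item 1 is the first fact above. By the second, multiplying $f^w$ on either side by a fixed smooth cut-off $\theta(x)$ gives $(\theta f)^w+O(h^{1/2-\eta})$.

*Change of chart.* We claim that for compactly supported $f$, the operator $f^w$ is independent of the chart up to $O(h^{1/2-\eta})$. Let $\Phi$ be a volume preserving change of chart. The kernel is $O(h^\infty)$ away from the diagonal. Near the diagonal put $z=x-y$ and $\bar x=(x+y)/2$. By symmetry in $x$ and $y$,
$$\Phi(x)-\Phi(y)=Az,\qquad A=d\Phi(\bar x)+O(z^2),\qquad \tfrac12(\Phi(x)+\Phi(y))=\Phi(\bar x)+O(z^2).$$
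The transformed operator has phase $z\cdot\xi/h$ and amplitude
$$f\big(\tfrac12(\Phi(x)+\Phi(y)),A^{-T}\xi\big)|\det A|^{-1}=f\big(\Phi(\bar x),d\Phi(\bar x)^{-T}\xi\big)+h^{-1/2-\eta}\sum z_iz_j\,r_{ij},$$
where $|\partial^kr_{ij}|\le C_kh^{-k/2}$. Integration by parts replaces each $z_i$ by $ih\partial_{\xi_i}$, which gains $h^{1/2}$. This proves the claim.

*Items 2 and 4.* By the claim, item 2 reduces to a single chart, where it is the product expansion with $k=1$. For item 4, let $b_h$ be $b$ smoothed at the scale $h^{1/2}$. Then $b-b_h=O(h^{\alpha/2})$, and $h^{k/2}\partial^kb_h=O(h^{\alpha/2})$ for $k\ge1$. The same expansion applies.

*Item 3.* Subtracting a constant, we may assume that $f$ has compact support. In a chart, with the coefficients extended to $\mathbb R^n$, we have $P=p_h^w+O(h^2)$. By (4.1),
$$h^{k/2}|\partial^kp_h|\le C_kh^{1+\alpha/2}\langle\xi\rangle^2\qquad\text{for }k\ge3.$$
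The terms of order $0$ and $2$ cancel in a commutator. The expansion with $k=3$ therefore gives
$$\chi_j\,\tfrac ih[P,(\tilde\chi_jf)^w]\,\chi_j=\chi_j(\tilde\chi_jH_{p_h}f)^w\chi_j+O(h^{\alpha/2-\eta}).$$
The two terms containing $\frac ih[P,\chi_j]=(H_{p_h}\chi_j)^w$ add up to $(fH_{p_h}\chi_j^2)^w+O(h^{1/2-\eta})$. Since $\sum\chi_j^2=1$, their sum over $j$ is $O(h^{1/2-\eta})$ by the claim.

*Estimate (4.4).* In each chart, compose $P$ on the left with the quantization of $\tilde\chi_j(1-\chi(p_h))/p_h$ and use the expansion with $k=1$. ∎

### 4.3 Positivity from local limits

Let $f\in S(1)$. A *local limit of $f$ at $\rho$* is a locally uniform limit
$$\bar f(\zeta)=\lim f(\rho_h+h^{1/2}\zeta),\qquad \zeta\in T_\rho(T^*M)\simeq\mathbb R^{2n},$$
taken in a chart along a sequence $h\to0$, $\rho_h\to\rho$. Every such sequence has a subsequence along which the limit exists. All derivatives of $\bar f$ are bounded. We write $\bar f^w$ for its Weyl quantization with $h=1$.

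**Lemma 4.2.** *Let $f\in S(1)$ be real. If $\bar f^w\ge c$ for every local limit $\bar f$, then $\operatorname{Op}(f)\ge c-o(1)$ as $h\to0$.*

*Proof.* Fix $j$ and let $q_h(\zeta)=(\tilde\chi_j(f-c))(h^{1/2}\zeta)$. By (4.3) it suffices to show that $q_h^w\ge-o(1)$ in the calculus with $h=1$. By assumption, every limit of translates of $q_h$, as $h\to0$, has a non-negative quantization.

Let $T_\zeta$ be the unitary phase space translations. Every Hilbert–Schmidt operator $Z$ satisfies the wave packet identity
$$\int\|ZT_\zeta^*u\|^2\frac{d\zeta}{(2\pi)^n}=\|Z\|_{HS}^2\|u\|^2. \tag{4.5}$$
Take $Z=c_Re^{-|x|^2/R^2}e^{-|D|^2/R^2}$, normalized by $\|Z\|_{HS}=1$, and consider
$$A_R=\int T_\zeta Z^*\,(T_\zeta^*q_h^wT_\zeta)\,ZT_\zeta^*\,\frac{d\zeta}{(2\pi)^n}.$$
The integration over positions multiplies the kernel of $q_h^w$ by $e^{-|x-y|^2/2R^2}$. The integration over momenta does the same on the Fourier side. So the symbol of $A_R$ is the convolution of $q_h$ with a Gaussian of width $1/R$, and $\|A_R-q_h^w\|\le C/R$ uniformly in $h$.

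Fix $R$. By the singular value decomposition, $Z=Z_1Z_2$ with $Z_1$ compact and $Z_2$ Hilbert–Schmidt. We claim that
$$Z_1^*\,(T_\zeta^*q_h^wT_\zeta)\,Z_1\ge-o(1)\qquad\text{uniformly in }\zeta .$$
Indeed, along any sequence $h\to0$, $\zeta=\zeta_h$, a subsequence of the operators $T_\zeta^*q_h^wT_\zeta=q_h(\zeta+\cdot)^w$ converges weakly to a non-negative operator. Composing with $Z_1^*$ and $Z_1$ turns weak convergence into norm convergence.

Now (4.5) for $Z_2$ gives $A_R\ge-o(1)$. We let $h\to0$ and then $R\to\infty$. ∎

## 5 Proof of Theorems 2.2 and 2.5 on the control of eigenfunctions

In this section and the next, the flow has a fast direction. We fix a non-negative $a\in C_c^\infty(T^*M)$ such that $\{a>0\}\cap S^*M$ is controlling.

### 5.1 The escape function

**Theorem 5.1 (Escape function).** *There are $\nu\in(0,1)$ and $\chi\in C_c^\infty((-\frac12,\frac12);[0,1])$, equal to $1$ near $0$, with the following property. For every $K>1$ there are $C_1>0$ and a real smooth function $G=G_h$ on $T^*M$, supported in a fixed compact set, such that:*

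1. *With constants independent of $h$,*
$$|G|\le C_2\log(1/h),\qquad |G(\rho)-G(\rho')|\le C\log\big(2+h^{-1/2}d(\rho,\rho')\big),$$
*and $|\partial^kG|\le C_kh^{-k/2}$ for $k\ge1$.*
2. *The function $q:=H_{p_h}G$ belongs to $S(1)$.*
3. *Every local limit of $q+C_1a$ at a point $\rho$ has the form*
$$\chi(p(\rho))\,\big(f^+\circ\ell^+_\rho+f^-\circ\ell^-_\rho\big)+c,$$
*where $c\ge0$ is a constant and the first term is absent if $\chi(p(\rho))=0$. The functions $f^\pm$ are bounded and continuous on $\mathbb R$, and*
$$f^\pm\ge \mathbf 1_{\mathbb R\setminus Y^\pm}-\tfrac18$$
*for some Borel sets $Y^\pm$ that are $\nu$-porous on scales $K^{-1}$ to $K$.*

The proof is in Appendix A. What matters is that $\nu$ does not depend on $K$.

### 5.2 The positive commutator estimate

**Proposition 5.2.** *If $K$ is large enough, then for small $h$ and all $u\in H^2(M)$,*
$$\langle(\operatorname{Op}(q)+C_1\operatorname{Op}(a))u,u\rangle\ge\tfrac15\|u\|^2-C\|Pu\|\,\|u\|. \tag{5.1}$$

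*Proof.* Consider a local limit as in Theorem 5.1, with $\chi(p(\rho))\neq0$. Let $\hat\ell^\pm$ be the Weyl quantizations of the linear forms $\ell_\rho^\pm$. The quantization of $f^\pm\circ\ell^\pm_\rho$ is $f^\pm(\hat\ell^\pm)$ in the sense of the spectral theorem. Put $\Pi^\pm=\mathbf 1_{Y^\pm}(\hat\ell^\pm)$ and
$$\omega=|\{\ell_\rho^+,\ell_\rho^-\}|,\qquad K'=K\min(1,\omega),\qquad \hbar=\omega/K'^2 .$$
A metaplectic operator conjugates $(\hat\ell^+,\hat\ell^-)$ to $(K'x_1,\pm K'\hbar D_{x_1})$. The sets $Y^\pm/K'$ are $\nu$-porous on scales $\hbar$ to $1$. By Lemma 3.4, $\hbar\to0$ as $K\to\infty$, uniformly in $\rho$.

By Theorem 2.1 we can therefore fix $K$ so that $\|\Pi^-\Pi^+\|\le\frac12$ for all local limits. Two orthogonal projections satisfy $\Pi^++\Pi^-\le1+\|\Pi^-\Pi^+\|$. Hence
$$f^+(\hat\ell^+)+f^-(\hat\ell^-)\ge 2-\Pi^+-\Pi^--\tfrac14\ge\tfrac14 .$$
It follows that every local limit of $q+C_1a+1-\chi(p_h)$ has quantization at least $\frac14$. Lemma 4.2 and (4.4) give (5.1). ∎

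From now on $K$ is fixed in this way.

### 5.3 End of the proofs

*Proof of Theorem 2.5(1) and Theorem 2.2.* Apply Proposition 4.1 to $G/\log(1/h)\in S(1)$. This gives $\|\operatorname{Op}(G)\|\le C\log(1/h)$ and
$$\operatorname{Op}(q)=\tfrac ih[P,\operatorname{Op}(G)]+O\big(h^{\alpha/2}\log(1/h)\big).$$
Since $P$ is self-adjoint,
$$|\langle\operatorname{Op}(q)u,u\rangle|\le \frac{C\log(1/h)}h\|Pu\|\,\|u\|+o(1)\|u\|^2 .$$
With (5.1) this proves (2.1) with $P$ in place of $-h^2\Delta_g-1$. By (4.2), passing to $-h^2\Delta_g-1$ costs a term $O(h^{\alpha/2}\log(1/h))\|u\|$, which we absorb. Theorem 2.2 follows by Lemma 3.3. ∎

*Proof of Theorem 2.5(2), (4) and Corollary 2.3.* Let $\mu$ be a semi-classical measure, and suppose that $S^*M\setminus\operatorname{supp}\mu$ is controlling. By (3.2) we can choose $a$ with support disjoint from $\operatorname{supp}\mu$. Then $\|\operatorname{Op}(a)u_h\|\to0$, which contradicts (2.1). On an Anosov surface, Lemma 3.3 now gives $\operatorname{supp}\mu=S^*M$.

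In general we obtain a $\pm$-arc whose images by $\varphi^{\pm t}$, $t\ge0$, stay in $\operatorname{supp}\mu$. Their lengths tend to infinity. Parametrized from their midpoints, they have a subsequence converging to a complete curve tangent to $E^\pm$. This proves (4).

If $S^*\Omega$ is controlling, choose $a$ supported over $\Omega$. Then (2.1) gives, for large $E$,
$$\|u\|\le C\|u\|_{L^2(\Omega)}+\epsilon(E)\,\|(-\Delta_g-E)u\|,\qquad\epsilon(E)=CE^{-1/2}\log E. \tag{5.2}$$
This is (2.2) for large eigenvalues. The remaining eigenspaces are finitely many and finite dimensional, and no eigenfunction vanishes on $\Omega$, by unique continuation [2]. So (2.2) holds.

For (2.3) we use the criterion of Burq and Zworski [6]; see also [19]. For a non-negative self-adjoint operator with compact resolvent, an estimate (5.2) with $\epsilon(E)\to0$ implies observability in every time $T>0$, provided that no eigenfunction vanishes on $\Omega$. ∎

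*Proof of Corollary 2.6.* The geodesic flow of $g_0$ has a fast direction. By [3], every orbit of the group generated by the geodesic flow and one of the two fast horocycle flows has closure $S^*\Sigma$, where $\Sigma$ is a compact immersed totally geodesic complex submanifold.

The limit set of the images $\varphi^{\pm t}(\Gamma)$ of a $\pm$-arc contains such an orbit, so it meets $S^*\Omega$. Thus $S^*\Omega$ is controlling for $g_0$.

Under $C^2$-small changes of the metric, the dominated splitting persists and varies continuously [15]. Property (3.2) then persists with $2a_0$ in place of $a_0$ and a smaller $\nu_0$. We conclude by Theorem 2.5, whose item (3) is proved next. ∎

## 6 Proof of Theorems 2.4 and 2.5(3) on damped waves

By Lemma 3.3 it is enough to prove Theorem 2.5(3). Decreasing $\alpha$, we assume that $b\in C^{0,\alpha}$. By (3.2) we can choose $a=a_1(x)a_2(x,\xi)$ with smooth factors, $0\le a_1\le b$ and $0\le a_2\le1$. The sharp Gårding inequality gives
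$$\operatorname{Op}(a)\le b+o(1). \tag{6.1}$$

### 6.1 The resolvent estimate

Let $s>0$ be small and independent of $h$. By Theorem 5.1(1), $m=e^{-sG}$ is a weight with $\eta=C_2s$, and it is temperate uniformly in $s$. The symbols $e^{\mp sG}$ are bounded in $S(m^{\pm1})$ uniformly in $s$, and $|h^{1/2}d(e^{sG})|_{1/m}=O(s)$. Put
$$W=\operatorname{Op}(e^{-sG}),\qquad W'=\operatorname{Op}(e^{sG}).$$
Below, $o(1)$ refers to $h\to0$ with $s$ fixed, and the constants in $O(s)$ are independent of $s$ and $h$.

By Proposition 4.1(2), $WW'=1+O(s)+o(1)$. As $W$ and $W'$ are self-adjoint, $W$ is invertible, and
$$W^{-1}=W'(1+O(s)+o(1)),\qquad \|W^{\pm1}\|\le Ch^{-\eta}.$$
Items 3, 2 and 4 of the same proposition give
$$\tfrac ih[P,W]W^{-1}=-s\operatorname{Op}(qe^{-sG})W^{-1}+o(1)=-s\operatorname{Op}(q)+O(s^2)+o(1),$$
$$WbW^{-1}=b+o(1).$$

For $y\in[-s/20,1]$ let $Q=P-2ih(b+y)$. Given $u\in H^2(M)$, put $v=Wu\in H^2(M)$ and $w=WQu$. Then
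$$w=Pv-ih\big(s\operatorname{Op}(q)+2b+2y+O(s^2)+o(1)\big)v. \tag{6.2}$$
In particular $\|Pv\|\le\|w\|+Ch\|v\|$.

Assume $sC_1\le2$. We pair (6.2) with $v$ and take imaginary parts. By (5.1) and (6.1),
$$h^{-1}\|w\|\,\|v\|\ge\Big(\frac s5-\frac s{10}-Cs^2-o(1)\Big)\|v\|^2-C\|w\|\,\|v\| .$$
Fix $s$ so small that $Cs^2\le s/20$ and $\eta<\alpha/8$. Then $\|v\|\le Ch^{-1}\|w\|$ for small $h$, so
$$\|u\|\le Ch^{-1-2\eta}\|Qu\|. \tag{6.3}$$

Let $\tau=h^{-1}+iy$. By (4.2),
$$\|h^2(-\Delta_g-\tau^2-2i\tau b)u-Qu\|\le Ch^{1+\alpha/2}(\|Qu\|+\|u\|).$$
Since $2\eta<\alpha/2$, this error is absorbed in (6.3), and
$$\|u\|\le C|\tau|^{-1+2\eta}\,\|(-\Delta_g-\tau^2-2i\tau b)u\| .$$
The operator on the right is Fredholm of index zero from $H^2$ to $L^2$, so it is invertible. This proves (2.4) for $\operatorname{Re}\tau>0$. Complex conjugation gives the other sign.

### 6.2 Energy decay

This last step is standard. The operator $\mathcal A(v_0,v_1)=(v_1,\Delta_gv_0-2bv_1)$ generates a contraction semi-group on the energy space $\mathcal H=(H^1/\mathbb C)\times L^2$, and its resolvent is compact.

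It has no eigenvalue on the imaginary axis. For a non-zero imaginary eigenvalue, the energy identity gives $bv_1=0$, so $v_1$ is an eigenfunction of $\Delta_g$ that vanishes on an open set, which is excluded by [2]. For the eigenvalue $0$, the function $v_1$ is constant and $\Delta_gv_0=2bv_1$. Integrating gives $v_1=0$, and then $v_0$ is constant.

With (2.4), and after decreasing $\gamma$, we get $\|(z-\mathcal A)^{-1}\|\le C\langle z\rangle^2$ for $-\gamma\le\operatorname{Re}z\le1$. Shifting the contour in the inverse Laplace transform gives
$$\|e^{t\mathcal A}(2-\mathcal A)^{-4}\|\le Ce^{-\gamma t}.$$
By the moment inequality and $\|e^{t\mathcal A}\|\le1$, we have $\|e^{t\mathcal A}(2-\mathcal A)^{-1}\|\le Ce^{-\gamma t/4}$. This is (2.5) for $\sigma=1$. Interpolation with the bound on $H^1\times L^2$ gives the other values of $\sigma$. ∎

## Appendix A. Proof of Theorem 5.1 on the escape function

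Choose $a_0$, $T$ and $\nu_0$ as in (3.2), for $\mathcal U=\{a>0\}\cap S^*M$. Functions on $S^*M$ are extended to $T^*M\setminus0$ by composition with $\pi$. Choose $\chi$ with support so small that
$$\chi(p)\,a_0\le Ca. \tag{A.1}$$

### A.1 Distortion

The function $\partial_t\log\|d\varphi^{\pm t}|_{E^\pm}\|\big|_{t=0}$ is $\beta$-Hölder for some $\beta\in(0,1)$. Let $U^\pm$ be its average along the flow over a fixed long time. Then $U^\pm$ is $\beta$-Hölder and $U^\pm\ge U_{\min}>0$. Put
$$S_t^\pm=\int_0^tU^\pm\circ\varphi^{\pm t'}\,dt'.$$
This differs from $\log\|d\varphi^{\pm t}|_{E^\pm}\|$ by a bounded amount, so $\|d\varphi^{\pm t}\|\le Ce^{S_t^\pm}$ by (3.1). We give the arguments for the sign $+$ and drop it from $S_t^+$. The other sign follows by reversing time.

**Lemma A.1.** *For every $A>0$ there is $C_A$ with the following property. Let $\Gamma$ be a $C^1$ curve in $S^*M$ of length $r$, let $\rho\in\Gamma$, and let $t\ge0$ satisfy $re^{S_t(\rho)}\le A$. Then*
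$$\operatorname{length}(\varphi^t\Gamma)\le C_A\,re^{S_t(\rho)},\qquad \sup_{\Gamma}|S_t-S_t(\rho)|\le C_A\big(re^{S_t(\rho)}\big)^\beta .$$

*Proof.* As long as the supremum is at most $1$, the first bound holds. Since $U^+$ is $\beta$-Hölder and bounded below, the supremum is then at most
$$C\int_0^t\big(re^{S_{t'}(\rho)}\big)^\be\,dt'\le C'\big(re^{S_t(\rho)}\big)^\beta .$$
If $A=A_0$ is small, this is at most $1/2$, and we conclude by continuity in $t$. For larger $A$, the time during which $A_0\le re^{S_t(\rho)}\le A$ is bounded in terms of $A$. ∎

### A.2 Definition of the escape function before smoothing

Let $L=\frac12\log(1/h)$, and let $N$ be a constant to be chosen in terms of $K$. Take $\psi\in C_c^\infty((-N-1,N+1))$, non-negative and equal to $1/U_{\min}$ on $[-N,N]$. Put $\Psi(s)=\int_s^\infty\psi$ and $\Psi_0=\int\psi$. Define
$$G^\pm(\rho)=\int_0^\infty a_0(\varphi^{\pm t}\rho)\,\Psi(S^\pm_t(\rho)-L)\,dt,$$
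$$F^\pm(\rho)=U^\pm(\rho)\int_0^\infty a_0(\varphi^{\pm t}\rho)\,\psi(S^\pm_t(\rho)-L)\,dt .$$
We have
$$G^+(\varphi^s\rho)=\int_s^\infty a_0(\varphi^t\rho)\,\Psi(S_t(\rho)-S_s(\rho)-L)\,dt.$$
Differentiating at $s=0$, and doing the same for $G^-$, we find for $L>N+1$ that
$$\pm XG^\pm=F^\pm-\Psi_0\,a_0 . \tag{A.2}$$

**Lemma A.2.** *With constants that depend on $N$ but not on $h$:*

1. $0\le G^\pm\le CL$ *and* $0\le F^\pm\le C$.
2. *Let $\rho,\rho'\in S^*M$ be at distance $h^{1/2}r$. If $r\le1$, then*
$$|G^\pm(\rho)-G^\pm(\rho')|+|F^\pm(\rho)-F^\pm(\rho')|\le Cr^\beta.$$
*For all $r$, $|G^\pm(\rho)-G^\pm(\rho')|\le C\log(2+r)$.*
3. *On curves tangent to $E^0\oplus E^\mp$ of length $O(h^{1/2})$, the oscillations of $G^\pm$ and $F^\pm$ tend to zero uniformly as $h\to0$.*

*Moreover, there are $\nu,C_0>0$, independent of $N$, such that for small $h$:*

4. *Every $\pm$-arc of length $h^{1/2}r$ with $|\log r|\le N-C_0$ has a sub-arc of length $\nu h^{1/2}r$ on which $F^\pm\ge1$.*

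*Proof.* (1) This follows from $\partial_tS_t\ge U_{\min}$.

(2) The integrands at $\rho$ vanish after the time $t_*(\rho)$ defined by $S_{t_*}(\rho)=L+N+1$. We may assume $t_*(\rho)\ge t_*(\rho')$. If $r\le1$, Lemma A.1 applies up to the time $t_*(\rho)$. The integrands at $\rho$ and $\rho'$ then differ by at most $C(re^{S_t(\rho)-L})^\beta$, and the integral of this quantity is at most $Cr^\beta$.

If $1\le r\le e^L$, the same bound gives a contribution $O(1)$ up to the time when $S_t(\rho)=L-\log r$. At that time $S_t(\rho')\ge L-\log r-C$. So both integrands vanish after a further time $C\log(2+r)$. For $r>e^L$ we use (1).

(3) Choose $c\in(0,1)$ with $\lambda t\ge cS_t$. By (3.1) and Lemma A.1, the image of the curve at a time $t\le t_*$ has length at most $Ce^{-L+(1-c)S_t}\le Ce^{-cL}$. Since $t_*\le CL$, the oscillations are $O(L^2e^{-c\beta L})$.

(4) Let $\Gamma$ be the arc, and let $t_0$ be a time at which $\varphi^{t_0}\Gamma$ has length $1$. By the mean value theorem, $|S_{t_0}-L+\log r|\le C$ at some point of $\Gamma$. By Lemma A.1 this holds on all of $\Gamma$, with a constant independent of $N$. So the sub-arc of $\varphi^{t_0}\Gamma$ given by (3.2) comes from a sub-arc of $\Gamma$ of relative length at least some $\nu>0$.

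For $t\in[t_0,t_0+T]$ we have $|S_t-L+\log r|\le C_0$ on $\Gamma$, hence $\psi(S_t-L)=1/U_{\min}$. Thus $F^+\ge1$ on the sub-arc. ∎

We now fix $N=C_0+\log K$.

### A.3 Local limits

Let $h\to0$ and $\rho_h\to\rho$, with $|p(\rho)|\le\frac12$. By Lemma A.2(2), after passing to a subsequence, the functions
$$G^\pm(\rho_h+h^{1/2}\zeta)-G^\pm(\rho_h),\qquad F^\pm(\rho_h+h^{1/2}\zeta)$$
converge locally uniformly. By the same equicontinuity, the limits do not depend on the chart, as functions on $T_\rho(T^*M)$.

Suppose that $\ell_\rho^+(\zeta')=\ell_\rho^+(\zeta)$. Extend $d\pi_\rho(\zeta'-\zeta)$ to a continuous section of $E^0\oplus E^-$. By Peano's theorem it has an integral curve starting at $\pi(\rho_h+h^{1/2}\zeta)$. At time $h^{1/2}$ this curve is at distance $o(h^{1/2})$ from $\pi(\rho_h+h^{1/2}\zeta')$. By Lemma A.2(2) and (3), the limits for the sign $+$ take the same values at $\zeta$ and $\zeta'$.

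So the limits have the form
$$\bar G^\pm\circ\ell_\rho^\pm,\qquad \bar F^\pm\circ\ell_\rho^\pm . \tag{A.3}$$

Let $\Gamma_h$ be a suitably oriented unit speed curve tangent to $E^\pm$ with $\Gamma_h(0)=\pi(\rho_h)$. Then $F^\pm(\Gamma_h(h^{1/2}s))\to\bar F^\pm(s)$ locally uniformly. By Lemma A.2(4), the sets
$$Y^\pm=\{\bar F^\pm<1\}$$
are $\nu$-porous on scales $K^{-1}$ to $K$. Also $\bar F^\pm\ge\mathbf 1_{\mathbb R\setminus Y^\pm}$.

### A.4 Smoothing and final step

Let $\theta$ be a smooth probability density supported in the unit ball of $\mathbb R^{2n}$, and put $\theta_r=r^{-2n}\theta(\cdot/r)$. Fix a small $\varepsilon>0$ and let $r=\varepsilon h^{1/2}$. Near $\{|p|\le\frac12\}$, let $G_j^\pm=G^\pm*\theta_r$ in the canonical coordinates of the $j$-th chart. We define
$$G=\chi(p_h)\sum_j\chi_j^2\,(G_j^+-G_j^-).$$

Item 1 of Theorem 5.1 follows from Lemma A.2(1) and (2). For the factor $\chi(p_h)$ we use $h^{1/2}L\le C$ and the elementary bound $\min(d,1)L\le C\log(2+h^{-1/2}d)$.

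To compute $q=H_{p_h}G$ we use the commutator formula for mollifiers, as in [8, 9]. Fix a point $\rho_h$. Since $\sum\chi_j^2=1$ and $H_{p_h}\chi(p_h)=0$,
$$q=\chi(p_h)\sum_{j,\pm}\pm\Big[(H_{p_h}\chi_j^2)\big(G_j^\pm-G^\pm(\rho_h)\big)+\chi_j^2\,H_{p_h}G_j^\pm\Big]. \tag{A.4}$$
The vector field $H_p$ is $C^1$ and divergence free. It acts as $2|\xi|_gX$ on functions that are homogeneous of degree zero, and (A.2) holds in the sense of distributions. Therefore
$$\begin{aligned}\pm H_{p_h}G_j^\pm(z)={}&\big(2|\xi|_g(F^\pm-\Psi_0a_0)\big)*\theta_r(z)\\&\pm\int\big(H_{p_h}(z)-H_p(z')\big)\cdot\nabla\theta_r(z-z')\,\big(G^\pm(z')-G^\pm(\rho_h)\big)\,dz' .\end{aligned} \tag{A.5}$$
The integral is unchanged if $G^\pm(\rho_h)$ is replaced by any other quantity independent of $z'$.

Take $z$ within $h^{1/2}$ of $\rho_h$. By (4.1), $|H_{p_h}(z)-H_p(z')|\le Ch^{1/2}$ on the domain of integration, and $\partial^kH_{p_h}=O(h^{(1-k)/2})$ for $k\ge1$. The last factor of the integrand is bounded. Differentiating (A.4) and (A.5) in $z$ gives $q\in S(1)$, with seminorms depending on $\varepsilon$. This is item 2.

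For item 3, let $\rho_h\to\rho$ and $z=\rho_h+h^{1/2}\zeta$. If $\chi(p(\rho))=0$, the local limit of $q$ is zero. Otherwise we pass to a subsequence as in Section A.3. By (4.1), replacing $H_{p_h}(z)$ by $H_p(z)$ in (A.5) costs $O(\varepsilon^{-1}h^{\alpha/2})$. So the integral in (A.5) converges to
$$\int\big(dH_p(\rho)w\big)\cdot\nabla\theta_\varepsilon(w)\,\Big(\bar G^\pm\big(\ell^\pm_\rho(\zeta-w)\big)-\bar G^\pm\big(\ell^\pm_\rho(\zeta)\big)\Big)\,dw .$$
This is a function of $\ell_\rho^\pm(\zeta)$ alone, and it is $O(\varepsilon^\beta)$ by Lemma A.2(2), uniformly in $\zeta$.

The sum over $j$ of the first terms in the bracket of (A.4) has a limit with the same two properties. Indeed $\sum_jH_p\chi_j^2=0$, and the limit of each $G_j^\pm-G^\pm(\rho_h)$ is a function of $\ell_\rho^\pm$ within $O(\varepsilon^\beta)$ of $\bar G^\pm\circ\ell_\rho^\pm$. Likewise, the limit of $F^\pm*\theta_r$ is a function of $\ell^\pm_\rho$ within $O(\varepsilon^\beta)$ of $\bar F^\pm\circ\ell^\pm_\rho$.

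Writing $\rho=(x,\xi)$, we conclude that the local limit of $q$ is
$$\chi(p(\rho))\Big(f^+\circ\ell_\rho^++f^-\circ\ell_\rho^--4|\xi|_g\Psi_0\,a_0(\rho)\Big),\qquad \big\|f^\pm-2|\xi|_g\bar F^\pm\big\|_\infty\le C\varepsilon^\beta ,$$
where $C$ is independent of $\varepsilon$ and of the sequence $\rho_h$.

Fix $\varepsilon$ with $C\varepsilon^\beta\le\frac18$. Since $2|\xi|_g\ge1$, we get $f^\pm\ge\mathbf 1_{\mathbb R\setminus Y^\pm}-\frac18$. By (A.1), adding $C_1a(\rho)$ with $C_1$ large makes the constant term non-negative. This proves Theorem 5.1. ∎
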